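\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}\newcommand{\tm}{\tilde{\mathfrak m}}
\newcommand{\e}{\mathbf e}\newcommand{\sV}{\mathsf V}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}\,}\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newtheorem{thm}{Theorem}\newtheorem{pro}{Proposition}\newtheorem{lem}{Lemma}
\title{Ordinary cohomology of $GL_n$ over $\Q$ with $p$-adic integral coefficients, via Siegel varieties}
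\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

{\bf 1.1.}
To run the Taylor--Wiles method one must know in which degrees the mod $p$ cohomology of an arithmetic quotient survives localization at a non-Eisenstein maximal ideal. Mokrane and Tilouine \cite{MT} answered this question for Siegel varieties: if the ideal is ordinary and has large image, and if the weight is small with respect to $p$, only the middle degree survives. For Shimura varieties much more is now known, by the work of Lan--Suh \cite{LS}, Caraiani--Scholze \cite{CS} and Yang--Zhu \cite{YZ}, among others.

The group $GL_n$, $n\geq3$, has no Shimura variety. Its cuspidal cohomology fills an interval of degrees $[q_0,q_0+\ell_0]$, and torsion is abundant. Calegari and Geraghty conjectured that the non-Eisenstein mod $p$ cohomology is confined to the same interval (\cite{CG}, Conjecture B; see also the survey \cite{CSh}). Their patching method and the integral theory built on it, for instance \cite{TU}, assume this. The papers \cite{KT} and \cite{ACC} get around it by inverting $p$. Over $\Q$, the conjecture is elementary for $n=2$ and follows from the congruence subgroup property for $n=3$. We know of no earlier proof for any $n\geq4$. The closest work is that of Gholami \cite{Gh} on $GL_2$ over CM fields.

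We prove the conjecture for the ordinary part of the cohomology of $GL_n$ over $\Q$. The result holds for every $n$, every level and every weight, under hypotheses on the residual representation of the same nature as those of \cite{MT}. Our method does not reach the non-ordinary part, where the conjecture remains open.

\medskip\noindent{\bf 1.2.}
Fix $n\geq3$ and a prime $p>2n$. Put
$$m=\lfloor n/2\rfloor,\quad d=\frac{n(n+1)}2,\quad q_0=m(n-m),\quad \ell_0=\Big\lfloor\frac{n-1}2\Big\rfloor ,$$
so that $2q_0+\ell_0=d-1$. Let $E/\Q_p$ be a finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge it whenever this is convenient.

Let $L=GL_n$ and let $T$ be its diagonal torus. Let $K^p\subset L(\hat\Z^p)$ be a neat open subgroup, and $S\ni p$ a finite set of primes such that $K^p\supset\prod_{v\notin S}L(\Z_v)$. For $b\geq1$, let $I_b\subset L(\Z_p)$ be the group of matrices that are upper triangular and unipotent modulo $p^b$. The manifold
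$$Y_b=L(\Q)\backslash L(\A)/K^pI_b\,O(n)\R_{>0}$$
has dimension $d-1$. A dominant weight $\nu$ and an $\cO$-module $M$ define a local system $V_\nu(M)$ on it. We write $\cH_L$ for the $\cO$-algebra of Hecke operators outside $S$. The superscript $\ord$ denotes Hida's ordinary part (Section 2.1).

\medskip\noindent{\bf 1.3.}
Let $\Gamma=\mathrm{Gal}(\overline\Q/\Q)$. Let $D_v$ be a decomposition group at $v$, $\sigma_\infty$ a complex conjugation, and $\omega$ the mod $p$ cyclotomic character. Let $\m\subset\cH_L$ be a maximal ideal occurring in the cohomology of some $Y_b$. Scholze \cite{Sch} attaches to it a semisimple representation $\bar\rho:\Gamma\to GL_n(k)$. We make three assumptions.

\medskip
{\bf (LI)} $\bar\rho$ is absolutely irreducible, and $\wedge^2\bar\rho$ is either absolutely irreducible or the direct sum of an odd character and an absolutely irreducible representation.

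\medskip
{\bf (Gen)} For some $\sigma\in\Gamma$, the eigenvalues $\alpha_1,\dots,\alpha_n$ of $\bar\rho(\sigma)$ satisfy $\alpha_i/\alpha_j\neq\omega(\sigma)$ for all $i\neq j$.

\medskip
{\bf (Dist)} The Jordan--H\"older factors of $\bar\rho|_{D_p}\otimes\bar k$ are pairwise distinct.

\medskip\noindent{\bf Examples:}
(LI) and (Gen) hold if the image of $\bar\rho$ contains $SL_n(\F_p)$. They also hold if $\bar\rho$ is symplectic with odd multiplier and its image contains $Sp_n(\F_p)$. For (Gen), note that these two groups are perfect and contain elements with distinct eigenvalues. Condition (Dist) is the usual $p$-distinguishedness of Hida theory.

\medskip\noindent{\bf 1.4.} We can now state the main theorem.

\begin{thm}
Let $p>2n$, and assume {\bf (LI)}, {\bf (Gen)} and {\bf (Dist)}. For every $b\geq1$, every dominant $\nu$ and $M=k$, $\cO$ or $E/\cO$,
$$H^i(Y_b,V_\nu(M))^\ord_\m=0\qquad\text{unless}\quad q_0\leq i\leq q_0+\ell_0 .$$
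The module $H^{q_0}(Y_b,V_\nu(\cO))^\ord_\m$ is free over $\cO$, and $H^{q_0+\ell_0}(Y_b,V_\nu(E/\cO))^\ord_\m$ is cofree. All this is equally true with compact supports.
\end{thm}

\noindent{\bf Comments:}

1) The bound on $p$ depends on $n$ alone. We assume neither that $\bar\rho$ is self-dual nor that $\m$ lifts to characteristic zero.

2) The interval cannot be shortened, since a cuspidal representation contributes to each of its degrees.

3) Like Scholze's construction of $\bar\rho$, the proof uses Arthur's classification for symplectic groups \cite{Ar}. The last missing ingredients of that classification have been supplied in \cite{AG} and \cite{HD}.

\medskip
Let $T_b=\ker(T(\Z_p)\to T(\Z/p^b))$ and $\Lambda=\cO[[T_1]]$. Hida's Hecke algebra $\mathbf h_\m$ is a finite $\Lambda$-algebra. His non-abelian Leopoldt conjecture (\cite{H2}; \cite{KT}, Conjecture 1.1) predicts that its dimension is $\dim\Lambda-\ell_0$. We obtain one of the two inequalities, on every component.

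\begin{thm}
Under the hypotheses of Theorem 1, every irreducible component of $\mathrm{Spec}\,\mathbf h_\m$, including those of characteristic $p$, has dimension at least $\dim\Lambda-\ell_0=\lfloor n/2\rfloor+2$. The ordinary cohomology in degree $q_0+\ell_0$ satisfies an exact control theorem.
\end{thm}

The inequality was known for components through suitable classical points; see Newton's appendix to \cite{Han}. In Section 8 we also verify the bound on the length of the Taylor--Wiles complexes that is required in \cite{CG}.

\medskip\noindent{\bf 1.5.}
Here is the plan of the proof. The space $Y_1$ appears in the boundary of a Siegel variety $X$ of dimension $d$. Suppose that a class exists in a forbidden degree.
\begin{itemize}
\item The ordinary cohomology of the boundary contains copies of that of $Y_1$, shifted by every integer $j$ from $0$ to $d$. We choose $j$ so that the class lands in $H^d(\partial X)$. This forces $\min(j,d-j)\leq q_0$.
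\item After a preliminary twist, $H^d(X)$ is torsion-free and surjects onto $H^d(\partial X)$. So the class is congruent to Siegel eigenforms of characteristic zero, and the same holds for all its twists by Dirichlet characters with values in $k[y]/(y^\kappa)$.
\item Ribet's method converts these congruences into Selmer classes for twists of $\bar\rho\oplus\wedge^2\bar\rho$ or of its dual. The local condition at $p$ has dimension $\min(j,d-j)$. The Selmer groups must grow with $\kappa$.
\item The $+1$-eigenspace of $\sigma_\infty$ on this representation has dimension exactly $q_0$. So the Euler characteristic of the Selmer problem is $\leq0$, and we can choose twists whose Selmer groups stay bounded. This is a contradiction.
\end{itemize}

\medskip\noindent{\bf 1.6.}
The use of the Siegel boundary for torsion classes comes from \cite{Sch}. Shifting a class to the middle degree is the idea of \cite{ACC}, where it serves to prove local-global compatibility; the local computation behind it is due to Hauseux \cite{Hau}. Section 6 follows Ribet \cite{Ri}, with Fitting ideals as in Wiles \cite{Wi} and matrix algebras as in Bella\"iche--Chenevier \cite{BC1}. Section 5 adapts the method of Mazur and Rubin \cite{MR} for lowering Selmer ranks at auxiliary primes.

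\section{Cohomology of Siegel varieties and of their boundary}

Let $G=Sp_{2n}$, with Siegel parabolic $P=L\ltimes R$ and upper triangular Borel subgroup $B=TN$. In the coordinates $t_1,\dots,t_n$ of $T$, the positive roots are $t_it_j^{\pm1}$ for $i<j$, and $t_i^2$. For a dominant weight $\lambda$ put $h_i=\lambda_i+n+1-i$. We call $\lambda$ \emph{spread} if
$$h_n\geq n\quad\text{and}\quad h_i\geq5h_{i+1}\ \text{ for all }i<n.$$
Every congruence class of weights modulo $p-1$ contains spread weights.

For a neat $\tilde K\subset G(\hat\Z)$, let $X=G(\Q)\backslash G(\A)/\tilde K\,U(n)$. This is a connected Siegel variety of complex dimension $d$. Let $\partial X$ be its Borel--Serre boundary, and $X_P\subset\partial X$ the open stratum attached to $P$. Let $\cH_G$ be the Hecke algebra outside $S$, and $\cS:\cH_G\to\cH_L$ the unnormalized Satake map.

\subsection{Ordinary parts}

The following applies to both $L$ and $G$. Let $N_0$ be the group of upper unipotent matrices over $\Z_p$, and $T^+=\{t\in T(\Q_p):tN_0t^{-1}\subset N_0\}$. Let $I$ be the Iwahori subgroup and $I_1$ its pro-$p$ radical. The operators $U_t$, $t\in T^+$, are normalized by means of the lowest weight of the coefficients. The ordinary part is the largest summand on which they are invertible, and $T(\Q_p)$ acts on it. For a bounded below complex $C$ of smooth $k$-representations of the Borel subgroup, put
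$$\Ord^i(C)=H^i(T_1N_0,C)\otimes_{k[T^+]}k[T(\Q_p)],$$
where $T^+$ has its Hecke action.

We use three standard facts of Hida theory \cite{H1}. For their formulation with complexes see \cite{KT} \S6, \cite{ACC} \S5.2 and \cite{CN} \S2. The first two hold for $Y_b$, $X$ and the boundary strata.

\medskip
{\bf (H1)} Let $C$ be the direct limit, over all levels at $p$, of the cohomology complexes with coefficients in $k$. Then $\Ord^i(C)$ is the ordinary part of $H^i$ at level $I_1$.

\medskip
{\bf (H2)} At level $I_1$, projection onto the lowest weight line identifies the ordinary cohomology of $V_\lambda(k)$ with that of $k$. At level $I$ one obtains the eigenspace for a character of $T(\F_p)$. This character depends only on $\lambda$ modulo $p-1$, and every character arises. These identifications respect the Hecke operators outside $S$ and the $U_t$ with $t=(p^{a_1},\dots,p^{a_n})$.

\medskip
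{\bf (H3)} There is a perfect complex $F_\nu$ of $\Lambda$-modules, with an action of the Hecke operators in the derived category, such that for all $b$
$$F_\nu\otimes^{\mathbf L}_\Lambda\cO[T_1/T_b]\simeq R\Gamma(Y_b,V_\nu(\cO))^\ord .$$

\subsection{Localization of the boundary cohomology}

By \cite{Sch}, \S5.2 and Corollary 5.4.3, semisimple Galois representations are attached to all mod $p$ eigensystems of $GL_a$ and $Sp_{2a}$ over $\Q$. Their dimensions are $a$ and $2a+1$. It follows that an ideal of $\cH_L$ with irreducible representation does not occur in the boundary of the spaces attached to $L$ (see \cite{NT}, \S4).

The ideal $\tm=\cS^{-1}(\m)$ corresponds to
$$r\oplus1\oplus r^\vee,$$
where $r$ is the twist of $\bar\rho$ by a fixed power of $\omega$. Our three hypotheses are invariant under twists and duals.

\begin{lem}
(a) For $M=k,\cO,E$, restriction is an isomorphism
$$H^\bullet(\partial X,V_\lambda(M))_{\tm}\cong H^\bullet(X_P,V_\lambda(M))_{\tm}.$$
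(b) If $\lambda$ is spread, these groups vanish for $M=E$.
\end{lem}

\pf (a) Any other stratum has a Levi subgroup with a factor $GL_a$, $0<a<n$. So the Galois representation of an eigensystem occurring in it, with or without supports, contains $\sigma\oplus\sigma^\vee$ with $\dim\sigma=a$. But $r\oplus1\oplus r^\vee$ has only one constituent of dimension less than $n$. The other strata therefore contribute nothing.

(b) By the theorems of van Est and Kostant, the group is built from the cohomology of spaces attached to $L$, with coefficients $V_{\nu}(E)$. Up to a twist and duality, the infinitesimal character $(x_1>\dots>x_n)$ of $V_\nu$ is a rearrangement of $(\pm h_1,\dots,\pm h_n)$ for some choice of signs.

Only ideals of $\cH_L$ corresponding to $r$ or $r^\vee$ lie above $\tm$. Hence all this cohomology is interior, and is represented by square-integrable harmonic forms. By \cite{BW}, II.6.12, it vanishes unless $V_\nu|_{SL_n}$ is self-dual. Self-duality would give $x_1+x_n=x_2+x_{n-1}$. As $n\geq3$, this is a non-trivial linear relation among the $h_i$ with coefficients in $\{0,\pm1,\pm2\}$. A spread weight satisfies no such relation. QED

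\subsection{The middle degree}

\begin{lem}
Suppose that for some odd prime $v\notin S$, no root of $SO_{2n+1}$ takes the value $v$ on the Satake parameter of $\tm$ at $v$. Then $H^d(X,V_\lambda(\cO))_{\tm}$ is torsion-free and surjects onto $H^d(\partial X,V_\lambda(\cO))_{\tm}$.
\end{lem}

\pf Theorem 1.5 of \cite{YZ} states the following. Take a Shimura variety of abelian type, of dimension $d$, with hyperspecial level at an odd prime $v$. Take coefficients $\overline\F_p$, with $p$ greater than the Coxeter number. After localization at a parameter at $v$ on which no root takes the value $v$, one has $H^i=0$ for $i<d$ and $H^i_c=0$ for $i>d$.

We apply this to $GSp_{2n}$, whose Coxeter number is $2n$, at a principal level prime to $v$. The Hecke algebra of $G(\Q_v)$ preserves the connected components, and the condition on the parameter only involves its image in the adjoint group $SO_{2n+1}$. If the level is deep enough, the neutral component is a Galois covering of $X$ on which $V_\lambda(k)$ is constant. The Hochschild--Serre spectral sequences in group cohomology and group homology then give
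$$H^{d-1}(X,V_\lambda(k))_{\tm}=0,\qquad H^{d+1}_c(X,V_\lambda(k))_{\tm}=0.$$
The first equality gives torsion-freeness. The second gives $H_c^{d+1}(X,V_\lambda(\cO))_{\tm}=0$, hence the surjectivity. QED

\subsection{Shifting the degree}

Assume that $K^p$ lies in a principal congruence subgroup of level $M_0\geq3$ prime to $p$. Let $M_1$ be a multiple of $M_0$, with prime factors in $S-\{p\}$, such that $K^p$ contains the principal congruence subgroup of level $M_1$. Let $\tilde K^p$ be the product of $K^p$ and the principal congruence subgroup of level $M_1$ of $G(\hat\Z^p)$. It is neat.

Let $X_P^1$ be the open and closed part of $X_P$ lying over the trivial class in $P(\A_f^p)\backslash G(\A^p_f)/\tilde K^p$. It is a union of torus bundles over spaces attached to $L$ of tame level $K^p$. The $p$-power torsion cohomology of the fibres dies as the level at $p$ grows. So, with coefficients in $\cO/\varpi^a$, its cohomology complex at infinite level at $p$ is
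\begin{equation}
\mathrm{Ind}_{P(\Q_p)}^{G(\Q_p)}\Pi,\qquad \Pi=\varinjlim_{K_p}R\Gamma(Y_{K^pK_p},\cO/\varpi^a)
\end{equation}
(see \cite{ACC} \S5.4 and \cite{CN} \S4.1). In particular $\cH_L$ acts on $H^\bullet(X_P^1,V_\lambda(\cO/\varpi^a))$ and on the limit over $a$. The algebra $\cH_G$ acts through $\cS$.

For $\epsilon\in\{\pm1\}^n$, let $w_\epsilon$ be the Kostant representative such that $\det_L(w_\epsilon tw_\epsilon^{-1})=\prod t_i^{\epsilon_i}$. Put
$$a(\epsilon)=\#\{i:\epsilon_i=1\},\qquad j(\epsilon)=\sum_{\epsilon_i=1}(n+1-i).$$
The roots of $w_\epsilon^{-1}Rw_\epsilon$ are the $t_i^{\epsilon_i}t_{i'}^{\epsilon_{i'}}$ with $i\leq i'$. Such a root is positive exactly when $\epsilon_i=1$. Hence $j(\epsilon)=\dim(R\cap w_\epsilon Nw_\epsilon^{-1})$. Note that $j(-\epsilon)=d-j(\epsilon)$.

\begin{lem}
At level $\tilde K^pI_1$, the group $H^\bullet(X_P^1,k)^\ord$ is the abutment of an $\cH_L[T(\Q_p)]$-equivariant spectral sequence. Its initial terms in total degree $i$ are the
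$$H^{i-j(\epsilon)}(Y_1,k)^\ord,\qquad\epsilon\in\{\pm1\}^n.$$
On the term indexed by $\epsilon$, an element $t\in T(\Q_p)$ acts as $\alpha_\epsilon(t)\,w_\epsilon tw_\epsilon^{-1}$, for a character $\alpha_\epsilon:T(\Q_p)\to\F_p^\times$.
\end{lem}

\pf The argument is that of \cite{Hau} and \cite{ACC} \S5.3. Filter (1), with $a=1$, by the Bruhat cells $PwB$, where $w=w_\epsilon$. Let $J_w$ be the graded piece, and $J_w^0$ the subcomplex of functions supported on $PwN_0$. The latter is stable under $N_0T^+$. A strictly dominant $t$ is locally nilpotent on $J_w/J_w^0$, so $\Ord^i(J_w)=\Ord^i(J_w^0)$.

By Shapiro's lemma, evaluation at $w$ gives
$$H^i(T_1N_0,J_w^0)\cong H^i(T_1N_w,\Pi),\qquad N_w=P\cap wN_0w^{-1}.$$
This carries the Hecke action of $t$ to that of $wtw^{-1}$. We have $N_w=(N_0\cap L)\ltimes R_w$, where $R_w\cong\Z_p^{j(\epsilon)}$ acts trivially on $\Pi$.

Consider the Hochschild--Serre spectral sequence for $R_w$. A strictly dominant $t$ acts on $H^s(R_w,k)$ through corestriction from an open subgroup of $pR_w$. This corestriction is dual to restriction in degree $j(\epsilon)-s$. So it is zero for $s<j(\epsilon)$ and bijective for $s=j(\epsilon)$. Only the top row survives in the ordinary part. There $H^{j(\epsilon)}(R_w,\F_p)$ is a line, and $\alpha_\epsilon$ is the character by which $T(\Q_p)$ acts on it.

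Finally, $wT^+w^{-1}$ is contained in the monoid $T^+$ of $L$ and generates $T(\Q_p)$ as a group. So inverting it gives the ordinary part for $L$. We conclude by (H1). QED

\section{Galois representations}

Frobenius elements are geometric. We write $\mathrm{cyc}$ for the $p$-adic cyclotomic character, and $\mathrm{unr}(u)$ for the unramified character of $D_p$ sending Frobenius to $u$. Let $p_i\in T(\Q_p)$ have $i$-th coordinate $p$ and the other coordinates $1$. Fix an isomorphism $\overline\Q_p\cong\mathbb C$.

\begin{pro}
Let $\lambda$ be spread. Let $\pi$ be a discrete automorphic representation of $G(\A)$, cohomological for $V_\lambda$ and unramified outside $S$. Suppose that $\pi_p^I$ contains an ordinary eigenvector, on which $p_i$ acts by the unit $u_i$. Then there is a continuous semisimple representation $\rho_\pi:\Gamma\to SO_{2n+1}(\overline\Q_p)$, unramified outside $S$ and matching the Satake parameters of $\pi$ there, with the following properties.

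(a) $\rho_\pi|_{D_p}$ is upper triangular, with diagonal characters
$$\chi_1,\dots,\chi_n,1,\chi_n^{-1},\dots,\chi_1^{-1}$$
in this order, where $\chi_i=\mathrm{cyc}^{h_i}\mathrm{unr}(u_i)$.

(b) $\tr\rho_\pi(\sigma_\infty)=\pm1$.

(c) $\rho_\pi$ has no $n$-dimensional subrepresentation containing exactly one character from each pair $\{\chi_i,\chi_i^{-1}\}$.
\end{pro}

\pf The eigenvector shows that $\pi_p$ is a constituent of the unramified principal series whose character sends $p_i$ to $u_ip^{-h_i}$. The values of this character on the elements $\alpha^\vee(p)$ have valuation at least $2$ in absolute value. So the principal series is irreducible \cite{Cas}, and $\pi_p$ is unramified.

By \cite{Ar}, Theorem 1.5.2, $\pi$ has a parameter of dimension $2n+1$. It matches $\pi$ at all unramified places (\cite{Ta}, Lemma 4.1.1). No two of the numbers $0,\pm h_i$ differ by $1$. Hence the parameter is a sum of self-dual unitary cuspidal representations of orthogonal type, each regular algebraic up to twist. Exactly one of them has odd dimension.

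Let $\rho_\pi$ be the sum of their Galois representations (\cite{BLGGT}, Theorem 2.1.1). It is orthogonal by \cite{BC2}; see \cite{Sh} \S3 for an account. It is crystalline at $p$, with Hodge--Tate weights $0,\pm h_i$ and Frobenius eigenvalues $1$ and $(u_ip^{-h_i})^{\pm1}$. The Newton and Hodge polygons coincide and have distinct slopes, so weak admissibility gives (a).

By \cite{CLH}, complex conjugation has trace $0$ on the summands of even dimension and trace $\pm1$ on the remaining one. This gives (b).

The determinant of a subrepresentation as in (c) would be the product of $\mathrm{cyc}^s$ and a character of finite order, where $s=\sum\pm h_i$. The Jacquet--Shalika bound on the Satake parameters at a prime $v\notin S$ gives $|s|\leq n/2$. But $|s|\geq\frac34h_1>n$. QED

\section{Eisenstein congruences}

\subsection{Reductions}

By (H2), (H3) and Nakayama's lemma, Theorem 1 follows from
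\begin{equation}
H^i(Y_1,k)^\ord_\m=0\quad\text{for }i\notin[q_0,q_0+\ell_0].
\end{equation}
Indeed, (2) shows that a minimal complex representing $F_{\nu,\m}$ lives in degrees $[q_0,q_0+\ell_0]$. This gives all the statements without supports. The statements with compact supports follow because $\m$ does not occur in the boundary of $Y_b$.

To prove (2) we may enlarge $S$. By the two Hochschild--Serre spectral sequences, we may also replace $K^p$ by an open normal subgroup. So we assume that $K^p$ is as in Section 2.4.

Let $\chi$ be a Dirichlet character of odd order and of conductor prime to $S$, with values in a finite $k$-algebra $A$. We also view it as a character of $\Gamma$. Let $Y_1^\chi$ be the space of tame level $\{g\in K^p:\chi(\det g)=1\}$. The function $\chi\circ\det$ gives an isomorphism $Y_1^\chi\cong Y_1\times\mathrm{Im}\,\chi$, so
\begin{equation}
H^i(Y_1^\chi,A)=H^i(Y_1,k)\otimes_k\mathrm{Fun}(\mathrm{Im}\,\chi,A).
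\end{equation}
If $f\in H^i(Y_1,k)$ is a non-zero eigenvector, then $f\otimes(\chi\circ\det)$ generates a free $A$-module. Its eigensystem is that of $f$ twisted by $\chi$.

\begin{lem}
In proving (2), we may assume that $r=r_0\otimes\psi$, where $\psi$ is a Dirichlet character of prime order $\ell\nmid2p(p-1)$, unramified at $p$, and the following hold.

(a) The image of $r_0$ has order prime to $\ell$. Every character of $T(\Q_p)$ occurring in $H^\bullet(Y_1,k)^\ord_\m$ is the product of $\psi\circ\det$ and a character of order prime to $\ell$.

(b) $\psi|_{D_v}\neq1$ for all $v\in S$.

(c) Some $z\in\Gamma$ acts trivially on $r_0$ and on $\mu_{p^\infty}$, while $\psi(z)\neq1$.

The hypothesis of Lemma 2 then holds for infinitely many $v$.
\end{lem}

\pf Let $r_0$ be the original $r$. Choose $\ell$ prime to $2p(p-1)$, to the order of the image of $r_0$, and to the orders of the characters of $T(\Q_p)$ that occur. By the Chebotarev theorem there is a prime $v_0\notin S$, $v_0\equiv1\bmod\ell$, modulo which no $v\in S$ is an $\ell$-th power. Let $\psi$ have order $\ell$ and conductor $v_0$.

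Replace $Y_1$, $S$ and $\m$ by $Y_1^\psi$, $S\cup\{v_0\}$ and the twist of $\m$ by $\psi$. The summands of (3) attached to the different powers of $\psi$ are distinguished by the inertia group at $v_0$. So the new localized cohomology is the old one twisted by $\psi$. This gives (a) and (b). For (c), take $z$ in the inertia group at $v_0$.

Let $\sigma$ be as in (Gen). Multiplying it by a power of $z$, we may assume that $\psi(\sigma)\neq1$. The values of the roots of $SO_{2n+1}$ on $(r\oplus1\oplus r^\vee)(\sigma)$ are then the $\alpha_i/\alpha_j$ and certain elements of order divisible by $\ell$. None of them equals $\omega(\sigma)^{\pm1}$. Now apply the Chebotarev theorem. QED

\subsection{Choice of the shift}

We call $\eta\in\{\pm1\}^n$ \emph{small} if $a(\eta)\leq m$ and $j(\eta)-a(\eta)\leq q_0-m$. Note that
$$q_0-m=\binom m2+\binom{n-m}2 .$$

\begin{lem}
Every integer $j$ with $0\leq j\leq q_0$ equals $j(\eta)$ for some small $\eta$.
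\end{lem}

\pf The sums of $a$ distinct elements of $\{1,\dots,n\}$ take every integer value from $a(a+1)/2$ to $a(2n-a+1)/2$. Let $a$ be the largest integer $\leq m$ with $a(a+1)/2\leq j$.

If $a=m$, then $j\leq q_0\leq m(2n-m+1)/2$ and $j-a\leq q_0-m$. If $a<m$, then $j\leq a(a+3)/2\leq a(2n-a+1)/2$ and $j-a\leq\binom m2$. QED

\medskip
From here to the end of Section 6 \emph{we suppose that (2) is false}. Choose a character $\delta$ of $T(\Q_p)$ such that the localization $H^i(Y_1,k)^\ord_{\m,\delta}$ is non-zero in some forbidden degree.
\begin{itemize}
\item \emph{First case:} it is non-zero for some $i<q_0$. Let $q$ be the least such $i$, and put $j=d-1-q$. Then $0\leq d-j\leq q_0$.
\item \emph{Second case:} otherwise, let $q$ be the largest degree in which it is non-zero, and put $j=d-q$. Since $q\geq q_0+\ell_0+1=d-q_0$, we have $0\leq j\leq q_0$.
\end{itemize}
By Lemma 5 there is an $\epsilon$ with $j(\epsilon)=j$ such that $\epsilon$ or $-\epsilon$ is small. Call the small one $\eta$. Put
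$$\tilde\delta(t)=\alpha_\epsilon(t)\,\delta(w_\epsilon tw_\epsilon^{-1}).$$
By Lemma 4(a), the $\ell$-primary part of $\tilde\delta(p_i)$ is $\psi(p)^{\epsilon_i}$. Choose a spread weight $\lambda$ that corresponds under (H2) to the restriction of $\tilde\delta$ to $T(\F_p)$.

\subsection{The congruences}

\begin{pro}
Let $\kappa\geq1$ and $A=k[y]/(y^\kappa)$. Let $\chi$ be a Dirichlet character with values in $1+yA$ and conductor prime to $S$. Let $S'$ be the union of $S$ and the primes dividing the conductor. Then there exist:
\begin{itemize}
\item a non-empty finite set $\cP$ of representations $\pi$ as in Proposition 1, with $S'$ in place of $S$, such that $u_i$ reduces to $\tilde\delta(p_i)$;
\item a finite local $\cO$-algebra $\T\subset\prod_{\pi\in\cP}\overline\Q_p$ containing the traces of $\rho=(\rho_\pi)_{\pi\in\cP}$;
\item an $\cO$-algebra homomorphism $\theta:\T\to A$ such that
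$$\theta\circ\tr\rho=\tr\big((r\otimes\chi)\oplus1\oplus(r\otimes\chi)^\vee\big).$$
\end{itemize}
\end{pro}

\pf We use Hecke operators outside $S'$. By the Chebotarev theorem this does not change the localizations. Since $\mathrm{Im}\,\chi$ is a $p$-group, (3) shows that the same characters of $T(\Q_p)$ occur for $Y_1^\chi$ as for $Y_1$, and in the same degrees.

Take the group $\tilde K^p$ attached to the tame level of $Y_1^\chi$, and take level $I$ at $p$. Put
$$\mathbf D^i(M)=H^i(X_P^1,V_\lambda(M))^\ord_{\m,\tilde\delta}.$$
Here we localize at $\m\subset\cH_L$ and at the eigenvalues $\tilde\delta(p_i)$. In Lemma 3, the $\ell$-primary part of an eigenvalue of $p_i$ on the term indexed by $\epsilon'$ is $\psi(p)^{\epsilon_i'}$. Since $\psi(p)\neq\psi(p)^{-1}$, only the term $\epsilon'=\epsilon$ survives localization. With (H2), this gives isomorphisms of $\cH_L$-modules
$$\mathbf D^i(k)\cong H^{i-j}(Y_1^\chi,k)^\ord_{\m,\delta}.$$

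The groups $\mathbf D^i(\cO)$ are finite, by Lemma 1(b). In the first case $\mathbf D^{d-2}(k)=0$. So $\mathbf D^{d-1}(\cO)$ is torsion-free, hence zero, and $\mathbf D^{d-1}(k)\cong\mathbf D^d(\cO)[\varpi]$. In the second case $\mathbf D^{d+1}(k)=0$. So $\mathbf D^{d+1}(\cO)=0$, and $\mathbf D^d(k)\cong\mathbf D^d(\cO)/\varpi$. In both cases, $H^q(Y_1^\chi,k)^\ord_{\m,\delta}$ is a subquotient of $\mathbf D^d(\cO)$.

By Lemmas 1(a) and 2, $\mathbf D^d(\cO)$ is a quotient of the torsion-free $\cH_G$-module
$$\mathbf H=H^d(X,V_\lambda(\cO))^\ord_{\tm,\tilde\delta}.$$
Let $\T$ be the image of $\cH_G$ in $\End_\cO(\mathbf H)$. Then $\cH_G$ acts on $H^q(Y_1^\chi,A)^\ord_{\m,\delta}$ through $\T$. This module contains the free $A$-module generated by $f\otimes(\chi\circ\det)$, where $f$ is an eigenvector in $H^q(Y_1,k)^\ord_{\m,\delta}$. The action on it defines $\theta$.

By Lemma 1(b), $\mathbf H[1/p]$ consists of interior classes. It is therefore accounted for by discrete automorphic representations, on which $\cH_G$ acts semisimply (see \cite{MT}, \S2.1). This gives the set $\cP$ and the embedding of $\T$. The assertions about traces hold at Frobenius elements by the formula for $\cS$, hence everywhere by the Chebotarev theorem. QED

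\subsection{The local conditions at $p$}

For $1\leq i\leq2n+1$ put $i^*=2n+2-i$. Let $\bar\chi_1,\dots,\bar\chi_{2n+1}$ be the reductions of the characters of Proposition 1(a), for $\pi\in\cP$. They depend only on $\lambda$ and $\tilde\delta$, and $\bar\chi_{i^*}=\bar\chi_i^{-1}$.

By Proposition 2 with $\kappa=1$, these characters are the Jordan--H\"older factors of $(r\oplus1\oplus r^\vee)|_{D_p}$. For $i\leq n$, the $\ell$-primary part of $\bar\chi_i$ is $\psi^{\epsilon_i}|_{D_p}$. So $\bar\chi_i$ occurs in $r$ if $\epsilon_i=1$, and in $r^\vee$ if $\epsilon_i=-1$. Together with (Dist), this shows that \emph{the $2n+1$ characters $\bar\chi_i$ are pairwise distinct}.

Let $W_1=r$ if $\eta=\epsilon$, and $W_1=r^\vee$ otherwise. Put $W_2=\wedge^2W_1$. The characters occurring in $W_1$ are indexed by
$$J_+=\{i\leq n:\eta_i=1\}\cup\{i^*:i\leq n,\ \eta_i=-1\}.$$
Now $W_1$ is a subquotient of the reduction of a lattice in $\rho_\pi$. It thus inherits a $D_p$-stable full flag, whose graded pieces are the $\bar\chi_i$, $i\in J_+$, in increasing order of $i$. Choose a basis $(v_i)_{i\in J_+}$ adapted to this flag, and put
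$$W_1^+=\langle v_i: i\leq n\rangle,\qquad W_2^+=\langle v_i\wedge v_{i'}: i+i'<2n+2\rangle .$$
These subspaces are stable under the Borel subgroup of $GL(W_1)$ that fixes the flag, and in particular under $D_p$.

Clearly $\dim W_1^+=a(\eta)$. Let $i<i'\leq n$. The elements of $J_+$ lying in $\{i,i^*\}$ and in $\{i',i'^*\}$ have sum less than $2n+2$ exactly when $\eta_i=1$. Hence $\dim W_2^+=j(\eta)-a(\eta)$.

For a subrepresentation $W$ of $W_s$ $(s=1,2)$, put $W^+=W\cap W_s^+$. By (LI) there are at most four non-zero such $W$ in all, even over $\bar k$.

\begin{lem}
For each of these, $\dim W^+\leq\dim W^{\sigma_\infty=1}$.
\end{lem}

\pf By Proposition 1(b), the $+1$-eigenspace of $\rho_\pi(\sigma_\infty)$ has dimension $n$ or $n+1$. This dimension equals $2\dim W_1^{\sigma_\infty=1}+1$. So $\dim W_1^{\sigma_\infty=1}=m$, and consequently $\dim W_2^{\sigma_\infty=1}=q_0-m$. As $\eta$ is small, the lemma holds for $W=W_1$ and $W=W_2$.

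There remains the case $W_2=k\Omega\oplus W'$, where $\sigma_\infty\Omega=-\Omega$. The inequality for $W'$ follows from the one for $W_2$. Since $W_1$ is irreducible, the tensor $\Omega$ is non-degenerate, and $n=2m$. Its stabilizer in the Borel subgroup of $GL(W_1)$ is a solvable subgroup of $Sp_{2m}$, of dimension at most $m(m+1)$. Its orbit under the Borel subgroup thus has dimension at least $m(2m+1)-m(m+1)=m^2$. This exceeds $q_0-m\geq\dim W_2^+$, so $\Omega\notin W_2^+$. QED

\section{Selmer groups of twists}

For a finite set $\Sigma$ of primes, $\Gamma_\Sigma$ is the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$. With $A$, $\chi$ and $S'$ as in Proposition 2, and for $s=1,2$, put
$$\Sel_s(\chi)=\ker\Big(H^1(\Gamma_{S'},W_s\otimes\chi^s)\to H^1(D_p,(W_s/W_s^+)\otimes\chi^s)\Big).$$

\begin{pro}
There is a constant $C$ with the following property. For every $\kappa\geq2$, after enlarging $k$, there is a character $\chi$ as in Proposition 2 such that $\dim_k\Sel_s(\chi)\leq C$ for $s=1,2$.
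\end{pro}

We record two consequences of Lemma 4.

First, for $v\in S$, neither $1$ nor $\omega$ is a Jordan--H\"older factor of $W_s|_{D_v}$. So every $D_v$-subquotient of $W_s$ has $H^0=H^2=0$. Its $H^1$ is zero if $v\neq p$, and has the dimension of the subquotient if $v=p$.

Second, fix $e$ with $p^e>\kappa$, and let $F$ be the field cut out by $W_1$ and $\mu_{p^e}$. The element $z$ is central in $\mathrm{Gal}(F/\Q)$. It acts on $W_s$ by $\zeta^s$, where $\zeta$ has order $\ell$. Let $W$ be a subquotient of $W_s$ or of $W_s^\vee(1)$. Then $H^0(\Gamma,W)=0$ and $H^1(\mathrm{Gal}(F/\Q),W)=0$. So restriction to $\Gamma_F=\mathrm{Gal}(\overline\Q/F)$ is injective on $H^1(\Gamma,W)$.

\subsection{Auxiliary primes}

In this subsection we extend scalars to $\bar k$. Let $Q$ be a finite set of primes outside $S$ that split completely in $F$. For each $v\in Q$, fix an arithmetic Frobenius element $\phi_v$ and a generator $\tau_v$ of tame inertia.

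Let $W\subset W_s$ be a subrepresentation and let $u=(u_v)\in\bar k^Q$. Define $\Sel(W,Q,u)$ as the space of classes $c\in H^1(\Gamma_{S\cup Q},W)$ that vanish in $H^1(D_p,W/W^+)$ and satisfy
$$c(\tau_v)=u_v\,c(\phi_v)\quad\text{for all }v\in Q.$$
This makes sense because $D_v$ acts trivially on $W$. The dimension of this space is upper semicontinuous in $u$.

Let $\Sel^*(W,Q,u)\subset H^1(\Gamma_{S\cup Q},W^\vee(1))$ be the dual Selmer group. The local condition at $v\in Q$ has dimension $\dim W=\dim H^0(D_v,W)$. The Greenberg--Wiles formula and Lemma 6 therefore give
\begin{equation}
\dim\Sel(W,Q,u)-\dim\Sel^*(W,Q,u)=\dim W^+-\dim W^{\sigma_\infty=1}\leq0 .
\end{equation}

Put $C_0=\sum_W\dim H^1(\Gamma_S,W)$, the sum being over the subrepresentations of $W_1$ and of $W_2$. This number does not depend on $\kappa$.

\begin{lem}
There exist $Q$ and $u$, with $\#Q\leq C_0$, such that $\Sel(W,Q,u)=0$ for all $W$.
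\end{lem}

\pf We start from $Q=\emptyset$. It suffices to show that the sum $\sum_W\dim\Sel(W,Q,u)$, if it is positive, can be lowered by adding one prime.

Choose $W\subset W_s$ minimal such that $\Sel(W,Q,u)$ contains a class $c\neq0$. The span $W'$ of $c(\Gamma_F)$ is a subrepresentation. The image of $c$ in $H^1(W/W')$ dies on $\Gamma_F$, so $c$ comes from $H^1(\Gamma_{S\cup Q},W')$. It even comes from $\Sel(W',Q,u)$, because the map $H^1(D_p,W'/W'^+)\to H^1(D_p,W/W^+)$ is injective. By minimality, $W'=W$.

By (4) there is a class $c^*\neq0$ in $\Sel^*(W,Q,u)$. We claim that $\langle c(\sigma),c^*(\sigma)\rangle\neq0$ for some $\sigma\in\Gamma_F$. If not, then for all $\sigma,\sigma'\in\Gamma_F$,
$$\langle c(\sigma),c^*(\sigma')\rangle+\langle c(\sigma'),c^*(\sigma)\rangle=0 .$$
Replacing $\sigma$ by $z\sigma z^{-1}$ multiplies the first term by $\zeta^s$ and the second by $\zeta^{-s}$. Since $\zeta^{2s}\neq1$, both terms vanish. As $c(\Gamma_F)$ spans $W$, we get $c^*|_{\Gamma_F}=0$, a contradiction.

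By the Chebotarev theorem, there is a prime $v\notin S\cup Q$, split in $F$, such that $\langle c(\phi_v),c^*(\phi_v)\rangle\neq0$. Add it to $Q$. For $u_v=0$ all the Selmer groups are unchanged. So for all but finitely many $u_v$, none of them grows. We show that the one attached to $W$ shrinks.

Let $Z$ be the Selmer group of $W$ with no condition at $v$. Let $\alpha,\beta:Z\to W$ be evaluation at $\tau_v$ and at $\phi_v$. If $\alpha-u_v\beta$ had the same rank as $\alpha$ for general $u_v$, then $\beta(\ker\alpha)$ would lie in $\mathrm{Im}\,\alpha$. There would then be a class $c'\in Z$ with $c'(\tau_v)=c(\phi_v)$. The local pairings of $c'$ and $c^*$ vanish away from $v$. At $v$ the pairing is a non-zero multiple of $\langle c'(\tau_v),c^*(\phi_v)\rangle\neq0$. This contradicts the global reciprocity law. QED

\subsection{Proof of Proposition 3}

Take $Q$ as in Lemma 7. The set of $u\in\bar k^Q$ such that $\Sel(W_s,Q,u)=0$ for $s=1,2$ is Zariski open and non-empty.

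Choose one more prime $v_*$ whose Frobenius, in the field $F(v^{1/p}:v\in Q)$, is $z\prod_{v\in Q}\tau_v$. Then $v_*\equiv1\bmod p^e$, and no $v\in Q$ is a $p$-th power modulo $v_*$. Moreover $H^1(D_{v_*},W_s)=0$, since Frobenius acts by $\zeta^s\neq1$.

For $v\in Q\cup\{v_*\}$, let $\log_v:\Gamma\to\Z/p^e$ be the character of conductor $v$ with $\log_v(\tau_v)=1$. The group $1+yA$ is killed by $p^e$. So for $(a_v)\in k^Q$ we can define
$$\chi=(1+y)^{\log_{v_*}}\prod_{v\in Q}(1+a_vy)^{\log_v}.$$
For $v\in Q$ we have $\chi(\tau_v)=1+a_vy$ and $\chi(\phi_v)\equiv1+b_vy\bmod y^2$, where
$$b_v=\log_{v_*}(\phi_v)+\sum_{v'\in Q}\log_{v'}(\phi_v)\,a_{v'} .$$
The constant term of $b_v$ is non-zero in $k$. So the rational map $(a_v)\mapsto(a_v/b_v)$ is \'etale at the origin, hence dominant. After enlarging $k$, we can therefore choose the $a_v$ so that all the $a_v$ and $b_v$ are non-zero and $\Sel(W_s,Q,u)=0$ for $u=(a_v/b_v)$ and $s=1,2$. Then $S'=S\cup Q\cup\{v_*\}$.

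Let $c$ be a cocycle representing a class in $\Sel_s(\chi)$, and let $v\in Q$. Write
$$\chi^s(\tau_v)=1+y\alpha_v,\qquad\chi^s(\phi_v)=1+y\beta_v,$$
so that $\alpha_v\equiv sa_v$ and $\beta_v\equiv sb_v$ modulo $y$. Since $v\equiv1\bmod p^e$ and $y^{p^e-1}=0$, we have $1+\chi^s(\tau_v)+\dots+\chi^s(\tau_v)^{v-1}=1$. Evaluating $c$ on the relation $\phi_v\tau_v=\tau_v^v\phi_v$ then gives $y\beta_vc(\tau_v)=y\alpha_vc(\phi_v)$. Hence the reduction of $c$ to $A'=A/(y^{\kappa-1})$ satisfies
\begin{equation}
\beta_v\,c(\tau_v)=\alpha_v\,c(\phi_v)\qquad(v\in Q).
\end{equation}
All coboundaries satisfy (5). Let $Z'$ be the $A'$-module of classes in $H^1(\Gamma_{S'},W_s\otimes\chi^s\otimes_AA')$ that satisfy (5) and the condition at $p$.

We claim that $Z'=0$. Because $H^0(\Gamma,W_s)=0$, a class in $Z'$ killed by $y$ has the form $y^{\kappa-2}c_0$ with $c_0\in H^1(\Gamma_{S'},W_s)$. By (5), $c_0(\tau_v)=u_vc_0(\phi_v)$ for $v\in Q$. The class $c_0$ satisfies the condition at $p$ because $H^0(D_p,W_s/W_s^+)=0$. It is trivial at $v_*$. So $c_0\in\Sel(W_s,Q,u)=0$, which proves the claim.

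Thus $\Sel_s(\chi)$ lies in the kernel of reduction to $A'$, that is, in the image of $H^1(\Gamma_{S'},W_s)$. This last space has dimension at most $C_0+C_0\dim W_s$, which does not depend on $\kappa$. QED

\section{Proof of Theorem 1}

Fix $\kappa$, and take $\chi$ as in Proposition 3. Apply Proposition 2 to $\chi$ if $W_1=r$, and to $\chi^{-1}$ if $W_1=r^\vee$. Put
$$\sV_+=W_1\otimes\chi,\qquad\sV_0=A,\qquad\sV_-=\sV_+^\vee,$$
so that $\theta\circ\tr\rho$ is the trace of $\sV_+\oplus\sV_0\oplus\sV_-$. Put $J_0=\{n+1\}$ and $J_-=\{i^*:i\in J_+\}$. We shall show that
\begin{equation}
\kappa\leq n^2(C+C^2).
\end{equation}
Since $\kappa$ is arbitrary, this contradiction proves (2), and with it Theorem 1.

\subsection{A matrix algebra}

Let $\cA\subset\prod_{\pi\in\cP}M_{2n+1}(\overline\Q_p)$ be the $\T$-span of $\rho(\Gamma)$. It is a finite $\T$-algebra, and the trace maps it into $\T$. Taking adjoints for the symmetric forms of the $\rho_\pi$ defines a $\T$-linear anti-involution $\iota$ of $\cA$, with $\iota(\rho(g))=\rho(g)^{-1}$.

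Since the $\bar\chi_i$ are distinct, there is an $x_0\in\cO[D_p]$ with $\bar\chi_i(x_0)=i$ for $i\leq n$ and $\bar\chi_i(x_0)=0$ for $i>n$. Put $x=\rho(x_0)-\iota(\rho(x_0))$. In each $\rho_\pi$, the element $x$ is upper triangular, and its eigenvalues reduce to $1,\dots,n,0,-n,\dots,-1$. These are distinct in $k$, because $p>2n$.

Let $\e_1,\dots,\e_{2n+1}\in\cO[x]$ be the corresponding idempotents. They have sum $1$, and each has rank one in every $\rho_\pi$. They satisfy
\begin{gather}
\e_i\cA\e_i=\T\e_i,\qquad\iota(\e_i)=\e_{i^*},\notag\\
\e_i\rho(g)\e_{i'}=0\quad\text{for }g\in D_p\text{ and }i>i',\\
\iota=\mathrm{id}\ \text{ on }\ \e_i\cA\e_{i^*}.
\end{gather}
The first identity comes from the trace, and the second from $\iota(x)=-x$. For (8), let $v$ span the image of $\e_i$ in $\rho_\pi$. Then $\e_iM_{2n+1}\e_{i^*}$ is spanned by the map $w\mapsto\langle w,v\rangle v$. This map is self-adjoint because the form is symmetric.

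For $a\in\{+,0,-\}$ put $\e_a=\sum_{i\in J_a}\e_i$, and let $\cE=\prod_a\End_A(\sV_a)$. The reductions of the $\sV_a$ modulo $y$ are absolutely irreducible and distinct, so $A[\Gamma]\to\cE$ is surjective. An element of $\T[\Gamma]$ that vanishes in $\cA$ has an image in $\cE$ which is orthogonal to all of $\cE$ for the trace form. This image is therefore zero. We obtain a surjection
$$\cA_A:=\cA\otimes_{\T,\theta}A\longrightarrow\cE .$$

The eigenvalues of $x$ show that $\e_i$ acts on $\sV_a$ as a projector of rank one if $i\in J_a$, and as zero otherwise. By (7), these projectors split a $D_p$-stable flag of $\sV_+$, whose graded pieces reduce to the $\bar\chi_i$, $i\in J_+$, in increasing order. Since the $\bar\chi_i$ are distinct, this is the flag of Section 4.4 tensored with $\chi$.

Let $i,i'\in J_a$. By surjectivity there are elements $g\in\e_i\cA\e_{i'}$ and $g'\in\e_{i'}\cA\e_i$ whose product has unit trace. It follows that $\e_i\cA\e_{i'}=\T g$ is free of rank one. Hence $\e_a\cA\e_a$ is a matrix algebra over $\T$.

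Put $M_{ab}=\e_a\cA_A\e_b$. We have shown that $M_{aa}=\End_A(\sV_a)$. So the kernel of $\cA_A\to\cE$ is $\bigoplus_{a\neq b}M_{ab}$. Since this kernel is an ideal,
\begin{equation}
M_{ab}M_{ba}=0\qquad(a\neq b).
\end{equation}

\subsection{A lower bound}

\begin{lem}
$\dim_kM_{+-}\geq\kappa$.
\end{lem}

\pf We first show that $\e_+\cA\e_-$ has non-zero image in each $\rho_\pi$. The algebra generated by $\rho_\pi(\Gamma)$ over $\overline\Q_p$ is semisimple and contains the $\e_i$. It is therefore the algebra of block diagonal matrices for a partition of $\{1,\dots,2n+1\}$. Each $J_a$ lies in a single part, and the partition is stable under $i\mapsto i^*$.

Suppose that $J_+$ and $J_-$ lie in different parts. By symmetry, $J_0$ lies in neither of these. So $J_+$ is itself a part, and it defines a subrepresentation forbidden by Proposition 1(c).

Thus $\e_+\cA\e_-$ is a faithful $\T$-module, and its Fitting ideal is zero. Fitting ideals commute with base change, so the Fitting ideal of the $A$-module $M_{+-}$ is zero as well. That ideal is generated by $y^{\dim_kM_{+-}}$. QED

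\subsection{An upper bound}

For $\{a,b,c\}=\{+,0,-\}$ put $\overline M_{ab}=M_{ab}/M_{ac}M_{cb}$. This is a bimodule over $\End(\sV_a)$ and $\End(\sV_b)$. So it has the form $\Hom_A(\sV_b,\sV_a)\otimes_AB_{ab}$ for a finite $A$-module $B_{ab}$.

\begin{lem}
There are injections
$$\Hom_A(B_{+0},A)\hookrightarrow\Sel_1(\chi),\qquad\Hom_A(B_{+-},A)\hookrightarrow\Sel_2(\chi).$$
\end{lem}

\pf Let $b\in\{0,-\}$ and $f\in\Hom_A(B_{+b},A)$. For $g\in\cA_A$, let $\Delta_f(g)\in\Hom(\sV_b,\sV_+)$ be the image of $\e_+g\e_b$ under $1\otimes f$. Then
$$\Delta_f(gg')=g\,\Delta_f(g')+\Delta_f(g)\,g' .$$
So $c_f(g)=\Delta_f(g)g^{-1}$ is a continuous cocycle of $\Gamma_{S'}$ with values in $\Hom(\sV_b,\sV_+)$.

If $c_f$ is a coboundary, there is a $\mu$ such that $\Delta_f(g)=g\mu-\mu g$ for all $g\in\Gamma$, and hence for all $g\in\cA_A$. Taking $g=\e_+$ gives $\mu=0$. So $\Delta_f=0$ and $f=0$. The map $f\mapsto[c_f]$ is therefore injective.

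Let $b=0$. By (7), the restriction of $c_f$ to $D_p$ takes values in $\bigoplus_{i\leq n}\e_i\sV_+=W_1^+\otimes\chi$. This gives the first injection.

Let $b=-$, so that $\Hom(\sV_-,\sV_+)=\sV_+\otimes\sV_+$. Let $\mathsf s$ be the interchange of the two factors. The map $\iota$ preserves $\overline M_{+-}$ and induces transposition on $\cE$. Hence $\iota\circ(\mathsf s\otimes1)$ is a bimodule endomorphism of $\overline M_{+-}$, that is, an endomorphism of $B_{+-}$. For $i\in J_+$, both $\iota$ and $\mathsf s\otimes1$ are the identity on $\e_i\overline M_{+-}\e_{i^*}\cong B_{+-}$, the former by (8). So $\iota=\mathsf s\otimes1$. For $g\in\Gamma$ we deduce
$$\mathsf s(\Delta_f(g))=\Delta_f(g^{-1})=-g^{-1}\Delta_f(g)g^{-1},$$
and therefore
$$\mathsf s(c_f(g))=g\,\mathsf s(\Delta_f(g))=-c_f(g).$$
Thus $c_f$ takes values in $\wedge^2\sV_+=W_2\otimes\chi^2$.

By (7), for $g\in D_p$ the tensor $c_f(g)$ lies in the sum of the $\e_i\sV_+\otimes\e_{i'}\sV_+$ with $i<i'^*$, that is, with $i+i'<2n+2$. The alternating tensors in this sum form $W_2^+\otimes\chi^2$. This gives the second injection. QED

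\subsection{End of the proof}

The ring $A$ is self-injective, so $\Hom_A(\,\cdot\,,A)$ preserves dimensions. Lemma 9 and Proposition 3 give
$$\dim_k\overline M_{+0}\leq nC,\qquad\dim_k\overline M_{+-}\leq n^2C .$$
Applying $\iota$, we also get $\dim_k\overline M_{0-}\leq nC$.

By (9), the product map $M_{+0}\otimes_AM_{0-}\to M_{+-}$ factors through $\overline M_{+0}\otimes_A\overline M_{0-}$. Its image thus has dimension at most $n^2C^2$, and its cokernel is $\overline M_{+-}$. So $\dim_kM_{+-}\leq n^2(C+C^2)$. With Lemma 8, this proves (6), and Theorem 1 follows. QED

\section{Application to a control theorem}

Let $F_\m$ be the localization at $\m$ of the complex of (H3), for $\nu=0$. Hida's algebra $\mathbf h_\m$ is the $\Lambda$-subalgebra of $\End_\Lambda(H^\bullet(F_\m))$ generated by $\cH_L$ and the $U_t$.

\medskip\noindent{\bf Proof of Theorem 2:}
By Theorem 1, $F_\m$ is represented by a complex of finite free $\Lambda$-modules in degrees $[q_0,q_0+\ell_0]$. Its top cohomology therefore commutes with base change. This is the control theorem:
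$$H^{q_0+\ell_0}(F_\m)\otimes_\Lambda\cO[T_1/T_b]\cong H^{q_0+\ell_0}(Y_b,\cO)^\ord_\m\qquad(b\geq1).$$

Let $\mathbf h'$ be the $\Lambda$-algebra generated by the Hecke operators acting on $F_\m$ in the derived category. It is finite and commutative, and it surjects onto $\mathbf h_\m$ with nilpotent kernel. Let $\mathfrak P$ be a minimal prime of $\mathbf h'$, and let $\mathfrak p$ be its inverse image in $\Lambda$. Let $\hat\Lambda_{\mathfrak p}$ be the completed local ring.

The algebra $\mathbf h'\otimes\hat\Lambda_{\mathfrak p}$ is a product of local rings, and its factor at $\mathfrak P$ is artinian. This factor cuts out a direct summand of $F_\m\otimes\hat\Lambda_{\mathfrak p}$. The summand is represented by a complex of free modules of length at most $\ell_0$. Its cohomology is non-zero and of finite length. Since $\hat\Lambda_{\mathfrak p}$ is regular, the acyclicity lemma gives $\dim\hat\Lambda_{\mathfrak p}\leq\ell_0$. Hence
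$$\dim\mathbf h'/\mathfrak P=\dim\Lambda/\mathfrak p\geq n+1-\ell_0=m+2 .\qquad\text{QED}$$

\section{Application to Taylor--Wiles systems}

Let $Q$ be a finite set of primes outside $S$. Let $K_1^p(Q)\subset K_0^p(Q)$ be open subgroups of $K^p$ obtained by shrinking it at $Q$. Assume that the first is normal in the second, with quotient a finite abelian $p$-group $\Delta_Q$. Let $Y_b(Q)$ be the space of level $K_1^p(Q)I_b$, and use Hecke operators outside $S\cup Q$.

\begin{thm}
Under the hypotheses of Theorem 1, for all $Q$, $b$ and $\nu$, the complex $R\Gamma(Y_b(Q),V_\nu(\cO))^\ord_\m$ is represented by a complex of finite free $\cO[\Delta_Q]$-modules in degrees $[q_0,q_0+\ell_0]$.
\end{thm}

\pf The group $\Delta_Q$ acts freely on $Y_b(Q)$, so the complex is perfect over the local ring $\cO[\Delta_Q]$. Its derived reduction modulo the maximal ideal computes the localized ordinary cohomology of $V_\nu(k)$ at level $K_0^p(Q)I_b$. By Theorem 1, this vanishes outside $[q_0,q_0+\ell_0]$. A minimal representative therefore has the required form. QED

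\medskip
This is the hypothesis on the length of the complexes in the patching argument of \cite{CG}. The same bound holds for any direct summand cut out by Hecke operators at $Q$.

\end{document}
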